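\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mcD}{\mathcal{D}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcQ}{\mathcal{Q}}
\newcommand{\mcX}{\mathcal{X}}
\newcommand{\mcY}{\mathcal{Y}}
\newcommand{\mcZ}{\mathcal{Z}}
\newcommand{\mfg}{\mathfrak{g}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\mfL}{\mathfrak{L}}
\newcommand{\hc}{\widehat{c}}
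\newcommand{\hz}{\widehat{z}}
\newcommand{\hT}{\widehat{\Theta}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\CT}{\operatorname{CT}}

\begin{document}

\title{On the modularity of arithmetic CM cycles through Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
The Lie algebra version of the Arithmetic Fundamental Lemma (AFL) concerns the locus where an element $x$ of a unitary Lie algebra lifts to an endomorphism of a $p$-divisible group. In \cite{Mih}, Mihatsch relates it to the group version for artinian intersections, and observes that such loci need not have the expected dimension. The AFL has since been proved, see \cite{Zh} and \cite{MZ}.

Much less is known about the global counterparts of these loci, the cycles of complex multiplication (CM) on integral models of Shimura varieties. Madapusi \cite{Mad} equips them with virtual classes of dimension one. His extension of Kudla's conjecture predicts that these classes, ordered by the value of the trace form at $x$, are the coefficients of a classical modular form. For Shimura curves over $\Q$, this holds in the arithmetic Chow group by a theorem of Kudla, Rapoport and Yang \cite{KRY}. In higher dimension, CM cycles are not built from divisors, so Borcherds products give no direct relations among them.

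We prove the arithmetic form of this prediction modulo numerical equivalence and away from the bad primes, for compact orthogonal Shimura varieties of every dimension $n\geq 3$. For unitary Shimura varieties, we prove it after pairing with the Hodge bundle or with any special divisor. All $x$ are included, whether regular or not. Section 2 constructs the arithmetic cycles, Section 3 treats special divisors, and Section 4 proves the theorem by induction on $n$.

\subsection{Statement of the results}
Let $F_0\neq\Q$ be a totally real field. Let either $F=F_0$ (the \emph{orthogonal case}) or let $F/F_0$ be a CM quadratic extension (the \emph{unitary case}). Let $V$ be an $F$-vector space with a symmetric (resp.\ hermitian) form $\langle\ ,\ \rangle$. We assume that it has signature $(n,2)$ (resp.\ $(n,1)$) at one real place and is positive definite at the others.

Let $G_0$ be the Weil restriction to $\Q$ of $SO(V)$ (resp.\ $U(V)$). The rational quadratic form $\tr_{F_0/\Q}\langle u,u\rangle$ has exactly two negative eigenvalues, and we let $G$ be the preimage of $G_0$ in its GSpin group. With its $n$-dimensional symmetric domain $\mcD$, the group $G$ forms a Shimura datum of Hodge type. We put
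$$\mfg:=\{x\in \operatorname{End}_F(V)\mid x^*=-x\},\qquad Q(x):=-\tfrac12\tr_{F_0/\Q}\tr_F(x^2).$$

Fix an even multiple $N$ of the discriminant of $F$ and a self-dual $\mcO_F[1/N]$-lattice in $V$. For $p\nmid N$, it defines lattices $V_p\subset V_{\Q_p}$ and $\mfg_p\subset\mfg_{\Q_p}$ and a hyperspecial subgroup $K_p$. Let $\Lambda\subset \mfg$ be a lattice with $Q(\Lambda)\subset\Z$ and $\Lambda_p=\mfg_p$ for $p\nmid N$. Let $K=K_N\prod_{p\nmid N}K_p$ be a neat level that preserves $\Lambda$ and acts trivially on $\Lambda^\vee/\Lambda$. We assume that
\begin{equation}\label{center}
K\text{ contains all scalars in $\widehat\Z^\times$ that are congruent to }1 \bmod 4.
\end{equation}
The Shimura variety $X$ of level $K$ is then also a Shimura variety for $G_0$. Let $E\subset\C$ be a number field that contains the reflex field, put $R=\mcO_E[1/N]$, and let $\mcX/R$ be the integral canonical model. It is smooth and projective, see \cite{Kis} and \cite{MP}.

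Arithmetic intersection numbers on $\mcX$ take values in
$$A(R):=\widehat{\mathrm{CH}}{}^1(\operatorname{Spec} R)_\Q=\R_E/\mfL(R).$$
Here $\R_E$ is the space of conjugation invariant real vectors indexed by the embeddings $\sigma:E\to\C$, and $\mfL(R)$ is the $\Q$-span of the vectors $(\log|\sigma(\varepsilon)|)_\sigma$ with $\varepsilon\in R^\times$. Half the sum of the coordinates is the usual arithmetic degree, taken modulo $\sum_{p\mid N}\Q\log p$.

For $m\in\Q$ and $\mu\in\Lambda^\vee/\Lambda$, the CM cycle $\mcZ(m,\mu)\to\mcX$ parametrizes the quasi-endomorphisms $x$ of the Kuga--Satake abelian scheme which have realizations in $\mu+\Lambda$ and satisfy $Q(x)=m$. Regular elements $x$ contribute CM points to its generic fiber, while singular elements can contribute components of higher dimension. In Section 2 we attach an arithmetic class $\hz(m,\mu,v)$ of dimension one to this scheme, depending on a parameter $v>0$. With $v=\operatorname{Im}\tau$ and $q=e^{2\pi i\tau}$, we form
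$$\hT_\mfg(\tau):=\sum_{m,\mu}\hz(m,\mu,v)\,q^me_\mu,$$
where $(e_\mu)$ is the standard basis of the Weil representation $\rho_\Lambda$ on $\C[\Lambda^\vee/\Lambda]$.

Pairing with a hermitian line bundle gives a series with coefficients in $A(R)$. We call such a series \emph{modular of weight $k$} if it has a \emph{modular lift}. By this we mean a smooth function on the upper half plane with values in $\R_E\otimes\C[\Lambda^\vee/\Lambda]$, of weight $k$ and type $\rho_\Lambda$, of at most polynomial growth as $v\to\infty$, whose Fourier coefficients lie in $\R_E$ and lift the given ones.

The connected components of $X_\C$ have the form $\Gamma\backslash\mcD^+$. If $u\in V$ has totally positive norm, we write $Y_u$ for the image of $\{z\in\mcD^+\mid z\perp u\}$ and call it a \emph{special divisor}.

\begin{thm}\label{main}
Let $n\geq 2$ and let $L$ be a hermitian line bundle on $\mcX$. Assume one of the following.
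\begin{enumerate}
\item[(a)] We are in the orthogonal case and $n\geq 3$.
\item[(b)] The class of $L$ in $\Pic(X_\C)_\Q$ is a linear combination of special divisors.
\end{enumerate}
Then $\langle\hT_\mfg(\tau),L\rangle$ is modular of weight $k=\frac12\dim_\Q\mfg$.
\end{thm}

There is no condition on $L$ in (a). Condition (b) always holds for the Hodge bundle, so the Faltings heights of the arithmetic CM cycles are the coefficients of a modular form. In the unitary case, the intersection of $\mcZ(m,\mu)$ with a special divisor is the global version of the intersection $\Delta\cap\Delta_x$ from \cite{Mih}. The theorem then says that the lengths in the Lie algebra AFL, together with all degenerate and archimedean terms, assemble to a modular form.

The theorem yields an analog in codimension $n$ of the algebraicity and factorization of Borcherds products. Let $f=\sum c(m,\mu)q^me_\mu$ be a weakly holomorphic form of weight $2-k$ and type $\overline\rho_\Lambda$ with rational coefficients. Let $\vartheta_\mfg(\tau)$ be the theta series of $(n-1,n-1)$-forms from \eqref{thetas} below. We write $\mathfrak F_T$ for the standard fundamental domain truncated at height $T$, and $d\mathrm{vol}$ for the hyperbolic measure.

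\begin{cor}\label{periods}
Let $D$ be a divisor on $\mcX$ such that $\mcO(D)$ satisfies (a) or (b). Assume that its generic fiber does not meet $\mcZ(m,\mu)$ whenever $c(-m,\mu)\neq0$. Then there is an element $\alpha\in E^\times\otimes\Q$ such that
\begin{align*}
-\log|\sigma(\alpha)|^2&=\lim_{T\to\infty}\int_{\mathfrak F_T}f(\tau)\cdot\Big(\int_{D_\sigma(\C)}\vartheta_\mfg(\tau)\Big)\,d\mathrm{vol}&&\text{for all }\sigma,\\
\operatorname{ord}_\mfp(\alpha)&=\sum_{m,\mu}c(-m,\mu)\,(\mcZ(m,\mu)\cdot D)_\mfp&&\text{for all }\mfp\nmid N.
\end{align*}
The multiplicities on the right are the virtual ones, see Remark \ref{length}.
\end{cor}

\begin{rmk}
We do not prove modularity in the arithmetic Chow group itself, which would require rational equivalences between CM points. We also do not treat the primes dividing $N$, the case $F_0=\Q$, or the line bundles that fail (b) when (a) does not apply. Case (a) is deduced from (b) with a theorem of Bergeron, Millson and Moeglin \cite{BMM}, which rests on Arthur's classification. Case (b) does not use it.
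\end{rmk}

We now explain the proof and its relation to earlier work. Under the stabilizer of a vector $u$, the Lie algebra $\mfg$ is the sum of the Lie algebra of $u^\perp$, a copy of $u^\perp$ and a trivial representation. So the restriction of $\hT_\mfg$ to $Y_u$ is essentially the intersection of the CM series of $Y_u$ with its series of special divisors. The latter is modular by Howard and Madapusi Pera \cite{HM}, and its coefficients again satisfy (b). This closes the induction.

The closest earlier result is due to Howard \cite{How}. He pairs the arithmetic CM cycles of a quaternionic Shimura surface with an embedded Shimura curve, and obtains a modular form by reduction to \cite{KRY}. Intersecting derived CM cycles with a modular series of divisors, and reducing to vectors of unit norm, are ideas from W.~Zhang's proof of the AFL \cite{Zh}. There the modular variable belongs to the divisors, while here it belongs to the CM cycles. Our Green forms are those of \cite{BGS} and \cite{GaS}. Modularity in cohomology goes back to Kudla and Millson \cite{KM}; see \cite{GT} for a recent survey. We also recall a lecture announcement of work by Gerth, Mihatsch, Sankaran and Yang on generating series of CM cycles on symplectic and unitary Shimura varieties. We have not seen a written account of it.

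\section{Arithmetic special cycles}
The restriction to $Y_u$ produces improper intersections of all kinds. We therefore give a construction of arithmetic classes that commutes with arbitrary pullbacks, and then prove a product formula, see Proposition \ref{product}. In this section, $R$ is either $\mcO_E[1/N]$ or $R_p:=\mcO_E\otimes\Z_{(p)}$ for a prime $p\nmid N$.

\subsection{Height classes}
An \emph{$R$-variety} is an integral projective $R$-scheme that is either vertical or flat with smooth generic fiber. Every integral projective $R$-scheme has a modification which is an $R$-variety. For a form $\eta$ of top degree on $Y(\C)$, we write $\int_Y\eta\in\R_E$ for the vector of its integrals over the $Y_\sigma(\C)$. Analytic data are always compatible with complex conjugation, and are void on vertical varieties. We put $dd^c=\frac{i}{2\pi}\partial\overline\partial$.

A \emph{Chern polynomial} of degree $r$ on an $R$-variety $T$ is a homogeneous polynomial in arithmetic Chern classes of hermitian vector bundles, plus a class $a(\eta)$ for a smooth $(r-1,r-1)$-form $\eta$. A Chern polynomial $P$ has a curvature form $\omega(P)$, and a height $(P|Y)\in A(R)$ on every $r$-dimensional cycle $Y$. See \cite[\S2]{GS} and \cite[\S2]{BoGS}. We have $\omega(a(\eta))=dd^c\eta$ and $(a(\eta)|Y)=\int_Y\eta$. Heights satisfy the projection formula, and the usual formulas for Chern classes of orthogonal sums and of twists by line bundles. If $\dim Y=r+1$ and $\ell$ is a non-zero rational section of a hermitian line bundle $L$ on $Y$, then
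\begin{equation}\label{divformula}
(P\cdot\hc_1(L)|Y)=(P|\dv\ell)-\int_Y\log|\ell|^2\,\omega(P).
\end{equation}

A \emph{height class} $\hz$ of degree $r$ on $T$ consists of a smooth closed $(r,r)$-form $\omega(\hz)$ and a linear map $Y\mapsto(\hz|Y)\in A(R)$ on $r$-dimensional cycles, such that
\begin{equation}\label{recip}
(\hz|\dv g)=\int_Y\log|g|^2\,\omega(\hz)
\end{equation}
for every non-zero rational function $g$ on an integral subscheme $Y$ of dimension $r+1$. Height classes can be pulled back, by pushing cycles forward. If $\dim T=r+1$, we define $\langle\hz,L\rangle$ by the right hand side of \eqref{divformula} with $Y=T$. This is independent of $\ell$ by \eqref{recip}. All of this extends to finite disjoint unions of $R$-varieties.

Let $s$ be a holomorphic section of a hermitian vector bundle $\mcE$ of rank $r$ on a complex manifold. We use the Mathai--Quillen form $\varphi(s)$ of type $(r,r)$ and its transgression $\nu(s)$ of type $(r-1,r-1)$, see \cite[\S3]{BGS} and \cite[\S2]{GaS}. Each is the product of $e^{-|s|^2}$ with a universal polynomial in $s$, $\nabla s$, their conjugates and the curvature. They commute with pullback. Multiplying $s$ by a constant $c$ has the same effect on them as multiplying $|\cdot|^2$ by $|c|^2$. They satisfy
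$$\varphi(0)=c_r(\mcE),\qquad\nu(0)=c_{r-1}(\mcE),\qquad dd^c\nu(\sqrt y s)=-y\tfrac{d}{dy}\varphi(\sqrt ys),$$
and, for orthogonal sums,
\begin{equation}\label{mult}
\varphi(s_1,s_2)=\varphi(s_1)\varphi(s_2),\qquad \nu(s_1,s_2)=\nu(s_1)\varphi(s_2)+\varphi(s_1)\nu(s_2).
\end{equation}
For $r=1$ we have $\nu(s)=e^{-|s|^2}$, and for $r=0$ we put $\varphi=1$ and $\nu=0$. With Euler's constant $\gamma$, define
$$\xi(s):=\int_1^\infty\nu(\sqrt ys)\frac{dy}y,\qquad \psi(s):=\gamma\,\nu(0)+\int_0^1\big(\nu(\sqrt ys)-\nu(0)\big)\frac{dy}y.$$
The form $\xi(s)$ is defined and smooth where $s\neq0$, while $\psi(s)$ is smooth everywhere. We have
\begin{equation}\label{ddc}
dd^c\xi(s)=\varphi(s),\qquad dd^c\psi(s)=c_r(\mcE)-\varphi(s).
\end{equation}
For $r=1$, the expansion of the exponential integral gives $\psi(s)+\xi(s)=-\log|s|^2$.

\begin{lem}\label{nowhere}
Let $Y$ be an $R$-variety of dimension $r\geq1$, and let $s$ be a nowhere vanishing algebraic section of a hermitian bundle $\mcE$ of rank $r$ on $Y$. Then
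$$(\hc_r(\mcE)|Y)=\int_Y\big(\psi(s)+\xi(s)\big).$$
\end{lem}
\begin{proof}
Put $\mcQ=\mcE/\mcO s$. On $Y\times\PP^1$, pull back the extension $0\to\mcO\to\mcE\to\mcQ\to0$ along the map $\mcQ(-1)\to\mcQ$ that vanishes at $\infty$. We obtain a bundle with a nowhere vanishing section that restricts to $(\mcE,s)$ at $0$ and to $(\mcO\oplus\mcQ,(1,0))$ at $\infty$. Choose a metric which is the given one at $0$, and is an orthogonal sum with $|1|=1$ at $\infty$.

By \eqref{ddc}, the Chern polynomial $\hc_r-a(\psi+\xi)$ has curvature zero. So its heights on $Y\times 0$ and $Y\times\infty$ agree. At $\infty$ we have $\hc_r=0$, and \eqref{mult} gives $\psi+\xi=-\log(1)\,c_{r-1}(\mcQ)=0$.
\end{proof}

\subsection{The class of a local equation}
Let $Z\subset T$ be a closed subscheme of an $R$-variety, with ideal $I$. A \emph{local equation of rank $r$} for $Z$ consists of
\begin{itemize}
\item a hermitian bundle $\mcE$ of rank $r$ on $T$ with a surjection $\mcE^\vee|_Z\to I/I^2$,
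\item a holomorphic section $s$ of $\mcE$ on a neighborhood $U$ of $Z(\C)$ that has zero scheme $Z_\C$ and induces this surjection.
\end{itemize}
A \emph{cutoff} is a function $\chi\in C_c^\infty(U)$ that equals $1$ near $Z(\C)$. Local equations and cutoffs can be pulled back along any morphism of $R$-varieties. A subscript $v$ will mean that the metric $|\cdot|^2$ of $\mcE$ is multiplied by $v$.

\begin{prop}\label{class}
These data define a height class $[Z,\chi]$ of degree $r$ that commutes with pullback. Its curvature is $\varphi(s)$ on the interior of $\{\chi=1\}$ and $dd^c(\chi\xi(s))$ away from $Z(\C)$. It has the following properties.
\begin{enumerate}
\item If $Z=T$, then $[Z,\chi]=\hc_r(\mcE)-a(\gamma\,c_{r-1}(\mcE))$.
\item If $r=1$ and $Z\neq T$, then $[Z,\chi]$ is the Cartier divisor $Z$ with the Green function $\chi\xi(s)$.
\item The class is additive for disjoint unions $Z=Z'\sqcup Z''$. It depends on $(\mcE,s)$ only through the surjection $\mcE^\vee|_Z\to I/I^2$ and the analytic data near the support of $\chi$.
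\item We have $[Z,\chi']-[Z,\chi]=a((\chi'-\chi)\xi(s))$ and
$$[Z,\chi]_v-[Z,\chi]=-a\Big(\chi\int_1^v\nu(\sqrt ys)\frac{dy}y\Big).$$
\end{enumerate}
\end{prop}
\begin{proof}
If $Z=T$, we use (1) as the definition. Otherwise choose a modification $T'\to T$ by an $R$-variety on which $I$ becomes the ideal of an effective Cartier divisor $D$. Choose a metric on $\mcO(D)$ such that $|1_D|=1$ outside a compact subset of the interior of $\{\chi=1\}$. Put $\mcF=\mcE(-D)$. Over $U$, the section $s'=s/1_D$ of $\mcF$ vanishes nowhere. Define a Chern polynomial on $T'$ by
\begin{equation}\label{defP}
P:=\hc_r(\mcE)-\hc_r(\mcF)+a(\eta),\qquad\eta:=-\psi(s)+\psi(s')+\chi\xi(s').
\end{equation}
Away from the support of $\log|1_D|$, the pairs $(\mcE,s)$ and $(\mcF,s')$ are isometric, so $\eta=\chi\xi(s)$ there. Hence $\eta$ extends by zero to a smooth form on $T'(\C)$. By \eqref{ddc}, the curvature of $P$ is the pullback of the form $\omega$ described in the statement.

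Now let $Y\to T$ be a morphism from an $R$-variety of dimension $r$. We pull back the local equation to $Y$ and define $([Z,\chi]|Y)$ by (1) if $Y$ maps into $Z$, and otherwise as the height of \eqref{defP} on a modification $Y'$ of $Y$.

This number does not depend on the metric on $\mcO(D)$. Indeed, two metrics can be interpolated over $Y'\times\PP^1$. The resulting Chern polynomial has curvature $\mathrm{pr}_{Y'}^*\omega$, which vanishes because $\dim Y'(\C)<r$. So its heights at $0$ and $\infty$ agree by \eqref{divformula}. The projection formula now shows that the number is independent of $Y'$ and depends only on the push-forward of $Y$ to $T$.

We claim that $(P|Y)=([Z,\chi]|Y)$ for every $r$-dimensional $Y\to T'$. This is the definition if $Y$ does not map into $D$. On $D$, the surjection $\mcE^\vee\to I/I^2\to\mcO(-D)|_D$ is a nowhere vanishing algebraic section of $\mcF$, and it agrees with $s'$ on complex points. So for $Y\to D$, Lemma \ref{nowhere} gives $(P|Y)=(\hc_r(\mcE)-a(\psi(0))|Y)$, which proves the claim. Applying the claim to a resolution of any $(r+1)$-dimensional integral subscheme in place of $T$, we deduce \eqref{recip} from \eqref{divformula}. Compatibility with pullback holds by construction.

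For (2), take $T'=T$ and use $\psi+\xi=-\log|\cdot|^2$. For (3), we may assume $\dim T=r$ and $Z\ne T$. Write $\hc_r(\mcE)-\hc_r(\mcF)=P_1\cdot\hc_1(\mcO(D))$, where $P_1=\sum_j(-\hc_1(\mcO(D)))^j\,\hc_{r-1-j}(\mcE)$. Then
\begin{equation}\label{local}
([Z,\chi]|T)=(P_1|D)-\int_{T'}\log|1_D|^2\,\omega(P_1)+\int_{T'}\eta,
\end{equation}
and the right hand side has the asserted properties. Finally, (4) follows from \eqref{defP} and the identities
\begin{gather*}
\hc_r(\mcE_v)=\hc_r(\mcE)-a(\log v\cdot\nu(0)),\\
\psi(\sqrt vs)-\psi(s)+\log v\cdot\nu(0)=\int_1^v\nu(\sqrt ys)\frac{dy}y=\xi(s)-\xi(\sqrt vs).\qedhere
\end{gather*}
\end{proof}

\begin{rmk}\label{length}
Assume that $\dim T=r$ and $Z(\C)=\emptyset$, with $T$ flat, and take $\chi=0$. Then \eqref{local} is the class of the zero cycle $c_{r-1}(\mcE|_D/\mcO_D(D))\cap[D]$. This is the localized top Chern class, and its push-forward to $\operatorname{Spec}R$ defines the virtual multiplicities in Corollary \ref{periods}. If $T$ is regular and $Z$ is artinian, then $I$ is locally generated by a regular sequence and we recover the length of $Z$, as used in \cite{Mih}.
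\end{rmk}

By (1) and (2), a class of rank one is a hermitian line bundle. For $A(R)$-valued functions of $v\geq1$, we write $h\sim h'$ if $h-h'$ is the image of a \emph{continuous} $\R_E$-valued function that tends to $0$ as $v\to\infty$. Since $\mfL(R)$ is countable, a constant function $h$ with $h\sim0$ is zero.

\begin{lem}\label{germproduct}
Let $\dim T=r+1$, and let $Z_1,Z_2\subset T$ have local equations $(\mcE_1,s_1)$ and $(\mcE_2,s_2)$ of ranks $r$ and $1$. Give $Z=Z_1\cap Z_2$ their orthogonal sum as local equation. Then, for any cutoffs,
$$([Z,\chi]_v|T)\sim\big\langle[Z_1,\chi_1]_v,[Z_2,\chi_2]_v\big\rangle.$$
\end{lem}
\begin{proof}
On a compact set where $s\neq0$, the forms $\varphi(\sqrt vs)$ and $\xi(\sqrt vs)$ and their derivatives decay exponentially in $v$. All curvature forms grow at most polynomially. So the choice of cutoffs is irrelevant, by Proposition \ref{class} (4). We drop the subscript $v$.

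\emph{Reduction to an algebraic section $s_2$:}\\
If $Z_2=T$, then $s_2=0$. Otherwise $s_2\mapsto 1_{Z_2}$ identifies $\mcE_2$ with $\mcO(Z_2)$ near $Z_2(\C)$, and this identification is algebraic on $Z_2$. Choose a metric on $\mcO(Z_2)$ that makes it an isometry near $Z_2(\C)$. By Proposition \ref{class} (3), we may replace $(\mcE_2,s_2)$ by $(\mcO(Z_2),1_{Z_2})$. In both cases, we may then replace $[Z_2,\chi_2]$ by $\hc_1(\mcE_2)-a(\psi(s_2))$.

\emph{Reduction to $s_2=0$:}\\
Let $\lambda$ be the standard section of $\mcO(1)$ on $\PP^1$ that vanishes at $0$, and use the Fubini--Study metric. On $T\times\PP^1$, consider the class of the local equation $(s_1,\lambda s_2)$ with cutoff $\chi_1$, and the product
$$[Z_1,\chi_1]\cdot\big(\hc_1(\mcE_2(1))-a(\psi(\lambda s_2))\big).$$
The product is a Chern polynomial on a modification $T'\times\PP^1$, so both satisfy \eqref{recip}. By \eqref{mult}, their curvatures agree on the interior of $\{\chi_1=1\}$. Elsewhere both are exponentially small. Applying \eqref{recip} to the coordinate of $\PP^1$ shows that the assertion at $\infty$ follows from the assertion at $0$.

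\emph{The case $s_2=0$:}\\
We have to show that $([Z,\chi]|T)\sim\langle[Z_1,\chi],\hc_1(\mcE_2)-a(\gamma)\rangle$, where $Z=Z_1$. For $Z_1=T$, this is the Whitney formula. Otherwise, we form \eqref{defP} for $s_1$ and for $(s_1,0)$ with the same divisor $D$. Let $\mcF_1$, $s_1'$ and $\eta_1$ belong to $s_1$, and put $\beta=\psi(s_1')+\xi(s_1')$. By \eqref{mult} and \eqref{ddc},
$$\eta=\eta_1c_1(\mcE_2)-\gamma\big(c_r(\mcE_1)-c_r(\mcF_1)\big)-\beta\,c_1(\mcO(D))+dd^c\kappa_1+\chi\,dd^c\kappa_2,$$
where
\begin{align*}
\kappa_1&=\int_0^1\big(\psi(\sqrt ys_1)-\psi(\sqrt ys_1')-\gamma c_{r-1}(\mcE_1)+\gamma c_{r-1}(\mcF_1)\big)\frac{dy}y,\\
\kappa_2&=\int_1^\infty\xi(\sqrt ys_1')\frac{dy}y.
\end{align*}
The form $\kappa_1$ has compact support, so $\int dd^c\kappa_1=0$. The integral $\int\chi\,dd^c\kappa_2=\int\kappa_2\,dd^c\chi$ is exponentially small. Moreover,
$$\hc_{r+1}(\mcE)-\hc_{r+1}(\mcF)=\big(\hc_r(\mcE_1)-\hc_r(\mcF_1)\big)\hc_1(\mcE_2)+\hc_r(\mcF_1)\hc_1(\mcO(D)).$$
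So it remains to see that $(\hc_r(\mcF_1)\hc_1(\mcO(D))|T')=\int\beta\,c_1(\mcO(D))$. By \eqref{divformula} and Lemma \ref{nowhere}, the left hand side is
$$\int_D\beta-\int_{T'}\log|1_D|^2\,dd^c\beta.$$
The function $\log|1_D|^2$ has compact support in the domain of $\beta$, so we conclude with the Poincar\'e--Lelong formula.
\end{proof}

\subsection{The generating series}
From now on we drop \eqref{center}, until the last step in the proof of Theorem \ref{main}. Over $R_p$, we allow any neat level that is hyperspecial at $p$.

Let $(W,Q)$ be an orthogonal sum of representations of $G$ of the following three kinds: the Lie algebra $\mfg$; the space $V$ with the form $\tr_{F_0/\Q}(t\langle u,u\rangle)$ for a totally positive $t\in F_0$; a trivial representation with a positive definite form. Let $\Lambda\subset W$ be a $K$-stable lattice with $Q(\Lambda)\subset\Z$, such that $K$ acts trivially on $\Lambda^\vee/\Lambda$.

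Then $W$ defines a polarized variation of Hodge structure of type $(-1,1),(0,0),(1,-1)$ on $\mcX(\C)$, with a local system $\mu+\Lambda$ for each $\mu$. (This holds over every embedding of $E$, since Hodge cycles on abelian varieties are absolute.) Let $\mcE_W$ be the graded piece $\mathrm{gr}^{-1}$ of the de Rham realization on $\mcX$. Its rank $r$ is $n$, $1$ and $0$ for the three kinds above.

A local section $x$ of the local system defines a holomorphic section $s_x$ of $\mcE_W$. Write $x=x_++x_-$, where $x_+$ is the component of type $(0,0)$. For $v>0$, we scale the Hodge metric so that
$$|s_x|^2=4\pi v\,|Q(x_-)|.$$
The vectors $x\in\mu+\Lambda$ with $Q(x)=m$ form a covering space $M(m,\mu)\to\mcX(\C)$, on which the $s_x$ define one section $s$.

\begin{thm}[Madapusi, see \protect{\cite[\S1]{Mad}}]\label{madapusi}
There are finite unramified $\mcX$-schemes $\mcZ_W(m,\mu)$ with the following properties.
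\begin{enumerate}
\item Their points over a geometric point of $\mcX$, for all $m$ and $\mu$, form an abelian group on which $\mu$ is additive and $m$ is a positive definite quadratic form.
\item The obstruction to deforming a point defines a surjection from $\mcE_W^\vee$ to the conormal sheaf of $\mcZ_W(m,\mu)$.
\item Over $\C$, the scheme $\mcZ_W(m,\mu)$ is the zero scheme of $s$ on $M(m,\mu)$, and the obstruction is induced by $s$.
\item These data are functorial in $(W,\Lambda)$, take orthogonal sums to fiber products, and commute with change of level and with pullback along morphisms of Shimura data.
\end{enumerate}
\end{thm}

We only use the classical schemes that underlie the derived schemes of \cite{Mad}. They consist of the quasi-homomorphisms of suitable abelian schemes whose de Rham or crystalline realizations lie in $W$ at all geometric points, and they do not depend on the choice of these abelian schemes. This description also shows the compatibility with pullback.

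For fixed $m$, choose an integer $l\in R^\times$ with $l^2>4m$, and pass to a finite \'etale cover $\mcX'\to\mcX$ whose level acts trivially on $\Lambda^\vee/l\Lambda$. Over $\mcX'$, the scheme $\mcZ_W(m,\mu)$ is a disjoint union of schemes $Z_i$ indexed by cosets of $l\Lambda$. Two distinct points of $Z_i$ over the same geometric point would have a difference with $l^2\leq Q\leq 4m$. So each $Z_i\to\mcX'$ is a closed immersion, and Theorem \ref{madapusi} provides a local equation for it. We view cutoffs $\chi_i$ as functions on $M(m,\mu)$, let $\chi$ be their sum, and put
\begin{equation}\label{defz}
\hz_W(m,\mu,v):=\sum_i[Z_i,\chi_i]+a\Big(\sum_{x\in\mu+\Lambda,\ Q(x)=m}(1-\chi(x))\,\xi(s_x)\Big).
\end{equation}
The sum converges with all derivatives, because $Q(x_+)-Q(x_-)=m+2|Q(x_-)|$ is a positive definite form. The curvature of \eqref{defz} is $\sum_x\varphi(s_x)$, which comes from $\mcX$. So we obtain a height class on $\mcX$ by pulling cycles back to $\mcX'$ and dividing by the degree. By Proposition \ref{class}, it does not depend on any choices. If the generic fiber of $\mcZ_\mfg(m,\mu)$ is finite, Remark \ref{length} shows that $\hz_\mfg$ is the virtual $1$-cycle with the Green form $\sum_x\xi(s_x)$.

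We put $\hT_W=\sum\hz_W(m,\mu,v)q^me_\mu$ and
\begin{equation}\label{thetas}
\theta_W:=\sum_{x\in\Lambda^\vee}\varphi(s_x)q^{Q(x)}e_x,\qquad\vartheta_W:=v\sum_{x\in\Lambda^\vee}\nu(s_x)q^{Q(x)}e_x.
\end{equation}
The curvature of $\hT_W$ is $\theta_W$. Let $\mathsf L=-2iv^2\partial/\partial\overline\tau$, which acts on Fourier coefficients as $v^2\partial/\partial v$. By Proposition \ref{class} (4), the coefficients of $\hT_W$ vary with $v$ only through smooth forms, and
\begin{equation}\label{lower}
\mathsf L\hT_W=-a(\vartheta_W).
\end{equation}

\begin{lem}[Kudla--Millson]\label{KMlemma}
The form $\theta_W(\tau)$ has weight $\frac12\dim_\Q W$ and type $\rho_\Lambda$, and is bounded as $v\to\infty$.
\end{lem}
\begin{proof}
The map $x_-\mapsto s_x$ identifies the negative definite real subbundle of $W_\R$ with $\mcE_W$. By Griffiths transversality, it takes the orthogonal projection of the flat connection to the Chern connection. So by \cite{Bra}, the form $\theta_W$ is locally a pullback of the theta form of \cite{KM} for the orthogonal group of $W$. See also \cite{Gar}. Boundedness follows from the compactness of $\mcX(\C)$.
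\end{proof}

For $m<0$, the class $\hz_W(m,\mu,v)$ is $a(\sum_x\xi(s_x))$. Its pairings are integrals, so they have canonical representatives in $\R_E$, which tend to $0$ as $v\to\infty$. \emph{The coefficients of negative index of a modular lift are always these representatives.} Indeed, they also tend to $0$ by the growth condition, and the difference is continuous with values in the countable set $\mfL(R)$. When we multiply series, the infinitely many terms involving a negative index are summed in $\R_E$ using these representatives.

No non-zero vector of $V$ is orthogonal to all of $\mcD^+$. So for $m>0$, the class $\hz_V(m,\mu,v)$ is the divisor $\mcZ_V(m,\mu)$ with Kudla's Green function $\sum_x\xi(s_x)$. All coefficients of $\hT_V$ are hermitian line bundles.

\begin{prop}\label{product}
Assume that $\mcE_W$ has rank $n$, and let $T$ be a connected component of $\mcX$. Then, for the direct sum of the lattices,
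$$(\hT_{W\oplus V}|T)=\big\langle\hT_W|_T,\hT_V|_T\big\rangle.$$
\end{prop}
\begin{proof}
We compare the coefficients of $q^m$. By \eqref{lower} and \eqref{mult}, applying $-v\,\partial/\partial v$ to either side gives the absolutely convergent sum
$$\sum_{Q(x_1)+Q(x_2)=m}\int_T\big(\nu(s_{x_1})\varphi(s_{x_2})+\varphi(s_{x_1})\nu(s_{x_2})\big).$$
So the difference of the two sides is independent of $v$, and it is enough to show that it is $\sim0$.

Pass to a cover on which the finitely many cycles for $W$ and $V$ with index in $[0,m]$ are disjoint unions of closed subschemes. The cycle for $W\oplus V$ is the disjoint union of the intersections of those whose indices add up to $m$. The terms with a negative index, and those that come from the second summand of \eqref{defz}, are exponentially small in total as $v\to\infty$. The finitely many remaining terms are compared in Lemma \ref{germproduct}.
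\end{proof}

\section{Special divisors}
We fix a prime $p\nmid N$ and work over $R=R_p$. We first decompose the series $\hT_V$. Then we show that its coefficients can be expressed by divisors with good reduction at $p$.

\subsection{Modularity}
We will use the following criterion of Borcherds \cite{Bor}, combined with the rationality theorem of McGraw \cite{McG}. Let $\Lambda\subset W$ be as above and $k=\frac12\dim_\Q W$. Let $M_k$ be the $\Q$-vector space of holomorphic forms of weight $k$ and type $\rho_\Lambda$ with rational coefficients. Consider a series $\sum_{m\geq0}b(m,\mu)q^me_\mu$, with $m\in Q(\mu)+\Z$, whose coefficients $b(m,\mu)=b(m,-\mu)$ lie in a $\Q$-vector space $B$. It lies in $M_k\otimes B$ if and only if
\begin{equation}\label{criterion}
\sum_{m,\mu}c(-m,\mu)\,b(m,\mu)=0
\end{equation}
for all weakly holomorphic $f=\sum c(m,\mu)q^me_\mu$ of weight $2-k$ and type $\overline\rho_\Lambda$ with rational coefficients. For such $f$, any smooth $\Phi$ of weight $k$ and type $\rho_\Lambda$, and $T\geq1$, Stokes' theorem gives
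\begin{equation}\label{stokes}
\CT_{v=T}(f\cdot\Phi)=\int_{\mathfrak F_T}f\cdot\mathsf L\Phi\ d\mathrm{vol},
\end{equation}
where $\CT$ denotes the constant Fourier coefficient.

Now let $W=V$ with $Q(u)=\tr_{F_0/\Q}(t\langle u,u\rangle)$. We assume that $t$ is a unit at $p$ and that $\Lambda_p=V_p$. The double cover of $G_0$ induced by the spin group of $(V,Q)$ depends only on the weights of $V$, so it is independent of $t$. Hence our Shimura datum maps to that of $\mathrm{GSpin}(V,Q)$. After shrinking the level away from $p$, we get a morphism from $\mcX$ to the integral model considered in \cite{HM}. The $\mcZ_V(m,\mu)$ and the Hodge bundle $\mcH:=\mcE_V^\vee$ are pulled back from there. We give $\mcH$ the metric $|z|^2=|(z,\overline z)|/(4\pi e^\gamma)$, where $(\ ,\ )$ is the bilinear form of $Q$. By Proposition \ref{class} (1), the vector $x=0$ contributes $-\hc_1(\mcH)-a(\log v)$ to $\hT_V$.

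By \cite[Theorem A]{HM}, a multiple of $f$ has a Borcherds product on the integral model. This is a rational section of a power of $\mcH$, with known divisor and norm. Its pullback gives the following identity in $\widehat\Pic(\mcX)_\Q$:
\begin{equation}\label{borcherds}
\Big(\sum_{m>0,\,\mu}c(-m,\mu)\mcZ_V(m,\mu),\ \Phi_f\Big)=c(0,0)\,\hc_1(\mcH),
\end{equation}
where $\Phi_f=\lim_{T\to\infty}\big(\int_{\mathfrak F_T}f\cdot\vartheta_V\,d\mathrm{vol}-c(0,0)\log T\big)$.

The passage from $\Phi_f$ to Kudla's Green functions is due to Ehlen and Sankaran \cite{ES}. We include an argument because we need uniformity on $\mcX(\C)$.

\begin{prop}\label{divisors}
Let $n\geq0$. There is a finite decomposition
$$\hT_V(\tau)=\sum_jg_j(\tau)\,L_j+a(\Psi(\tau))$$
with the following properties. The $g_j$ lie in $M_k$. The $L_j\in\widehat\Pic(\mcX)_\Q$ have generic fibers in the span of $\mcH$ and the $\mcZ_V(m,\mu)$ with $m>0$. The function $\Psi(\tau,z)$ is smooth in both variables, has weight $k$, type $\rho_\Lambda$ and real Fourier coefficients, and is $O(\log v)$ as $v\to\infty$, uniformly in $z\in\mcX(\C)$.
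\end{prop}
\begin{proof}
Put $v_x=\infty$ if $Q(x)<0$ and $v_x=1$ otherwise, and define
$$\Psi_0:=\sum_{x\in\Lambda^\vee}\Big(\int_v^{v_x}e^{-4\pi y|Q(x_-)|}\frac{dy}y\Big)q^{Q(x)}e_x.$$
This series converges with all derivatives and is $O(\log v)$. It satisfies $\mathsf L\Psi_0=-\vartheta_V$ and
$$\hT_V=\sum_{m\geq0,\,\mu}\hz_V(m,\mu,1)q^me_\mu+a(\Psi_0).$$

Multiply $\Psi_0$ by a function of $v$ that is $0$ for $v\leq2$ and $1$ for $v\geq3$, and extend the result from the fundamental domain to a function $\Psi_1$ of weight $k$. The Siegel theta function $\vartheta_V$ has weight $k-2$, and $\mathsf L\Psi_1+\vartheta_V$ has compact support on the modular curve. We want to solve $\mathsf L\Psi_2=-\mathsf L\Psi_1-\vartheta_V$ with $\Psi_2$ of weight $k$ and holomorphic at the cusp. By Serre duality, the obstruction space is dual to the cusp forms of weight $2-k$. It vanishes, because $F_0\neq\Q$ implies $k\geq2$. The Green operator gives a solution that is smooth in $z$.

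Put $\Psi=\Psi_1+\Psi_2$. After averaging with $\overline{\Psi(-\overline\tau)}$, it has real coefficients. The difference $\Psi_0-\Psi$ is holomorphic, also at the cusp. Hence
$$\hT_V-a(\Psi)=\sum_{m\geq0,\,\mu}L(m,\mu)q^me_\mu,$$
where $L(m,\mu)$ is $\hz_V(m,\mu,1)$ with a new metric. Multiply by $f$ and take the constant term at $v=T$. By \eqref{stokes}, the class $\sum c(-m,\mu)L(m,\mu)+c(0,0)\hc_1(\mcH)$ is the divisor in \eqref{borcherds} with the Green function
$$\sum_{x\neq0}c(-Q(x),x)\,\xi(s_x)\big|_{v=T}-c(0,0)\log T+\int_{\mathfrak F_T}f\cdot\vartheta_V\,d\mathrm{vol}.$$
This function is independent of $T$, and it tends to $\Phi_f$ away from the divisors involved. So \eqref{borcherds} shows that the $L(m,\mu)$ satisfy \eqref{criterion}. The criterion, applied to their span, finishes the proof.
\end{proof}

\subsection{A moving lemma}
Since $K_p$ is hyperspecial, each connected component of $X_\C$ is represented by an element $g\in G(\A_f^p)$, see \cite[Lemma 2.2.6]{Kis}. It has the form $\Gamma\backslash\mcD^+$ with $\Gamma=G(\Q)_+\cap gKg^{-1}$, and $\Gamma$ preserves $V_p$. We call $Y_u$ \emph{good} if $u\in V_p$ and $\langle u,u\rangle$ is a unit at $p$. A line bundle is \emph{good} if its class in $\Pic(X_\C)_\Q$ lies in the span of the good divisors. For $n=0$, every line bundle is good.

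For a $\Gamma$-invariant Schwartz function $\phi$ on $V(\A_f)$ and a totally positive $t\in F_0$, we put
$$Z(t,\phi):=\sum_{u\in\Gamma\backslash V,\ \langle u,u\rangle=t}\phi(u)\,Y_u.$$

\begin{lem}\label{moving}
\begin{enumerate}
\item Let $n\geq1$. Then $\mcH$ is good, and $Z(t,\phi)$ lies in the span of the good divisors if $\phi=1_{V_p}\otimes\phi^p$. In particular, the $L_j$ in Proposition \ref{divisors} are good.
\item Let $n\geq2$. Then every special divisor lies in the span of the good divisors.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $\lambda$ be a linear form on $\Pic(\Gamma\backslash\mcD^+)_\C$ that kills the good divisors. By Yuan, Zhang and Zhang \cite{YZZ}, the series
$$-\phi(0)\lambda(\mcH)+\sum_t\lambda(Z(t,\phi))\,q^t$$
is a holomorphic Hilbert modular form of positive weight. More precisely, it defines an automorphic form $h_\phi$ on the metaplectic cover of $SL_2(\A_{F_0})$, and $\phi\mapsto h_\phi$ is equivariant for the Weil representation at the finite places. In the unitary case, we apply their theorem to $V$ as a quadratic space over $F_0$ and restrict to $\mcD^+$.

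For a prime $\mfp\mid p$ of $F_0$, let $e_\mfp$ be the average over the upper unipotent matrices with entry in $\mfp^{-1}\mcO_\mfp$. The function $\prod_\mfp(1-e_\mfp)\phi$ is supported on the vectors of $V_p$ of unit norm. So $\prod_\mfp(1-e_\mfp)h_\phi=0$.

The form $h_\phi$ is invariant under each $SL_2(\mcO_\mfp)$, and $1-e_\mfp$ is injective on such forms. Indeed, $SL_2(\mcO_\mfp)$ and the above unipotent matrices generate $SL_2(F_{0,\mfp})$. So if $h$ is in the kernel, then $h^2$ is constant by strong approximation, and hence zero because its weight is positive. Removing the factors one at a time, we find $h_\phi=0$. Thus $\lambda$ kills all $Z(t,\phi)$, and a choice with $\phi(0)\neq0$ shows that it kills $\mcH$.

(2) Let $G^1$ be the Weil restriction of $\mathrm{Spin}(V)$ (resp.\ $SU(V)$). Good divisors push forward to multiples of good divisors. So we may replace $\Gamma$ by $G^1(\Q)\cap K^1$, where $K^1$ is a product of local factors and is hyperspecial at $p$.

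Let $\langle u,u\rangle=t$. Since $n\geq2$, the group $G^1(\Q)$ acts transitively on the vectors of norm $t$, and the stabilizer of $u$ is simply connected and satisfies strong approximation. It follows that $V\cap K^1u=\Gamma u$. The orbit $K^1u$ is open and compact in the adelic quadric of norm $t$. So $Y_u=Z(t,\phi)$ for every $K^1$-invariant $\phi$ whose restriction to this quadric is the characteristic function of $K^1u$.

After scaling by $F^\times$, we may assume that $u\in V_p$ is primitive at all primes of $F$ above $p$. By Witt's theorem, $K^1_pu$ is then the set of all primitive vectors of norm $t$. (Determinant and spinor norm can be adjusted because $u^\perp\cap V_p$ contains a self-dual lattice of rank $2$, resp.\ $1$.) So we can take for $\phi_p$ an alternating sum of functions $1_{bV_p}$ with $b\in F^\times$. Since $Y_{bw}=Y_w$, we have
$$Z(t,1_{bV_p}\otimes\phi^p)=Z\big(t/b\overline b,\ 1_{V_p}\otimes\phi^p(b\,\cdot)\big),$$
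and (1) applies.
\end{proof}

\section{The Lie algebra series}
We first keep $R=R_p$ and prove the theorem for good line bundles. Then we let $p$ vary.

\subsection{Choosing coordinates}
Let $u\in V\cap V_p$ be such that $t=\langle u,u\rangle$ is totally positive and a unit at $p$. The space $V'=u^\perp$ satisfies our assumptions with $n-1$ in place of $n$, and $V_p'=V_p\cap V'_{\Q_p}$ is self-dual. Let $G'\subset G$ and $\mfg'\subset\mfg$ be its group and its Lie algebra. Let $\mfg_u$ be the space of skew-adjoint endomorphisms of the line $Fu$, which is zero in the orthogonal case. For $w\in V'$, define $x_w\in\mfg$ by
$$x_w(y)=\langle y,u\rangle w-\langle y,w\rangle u.$$
Then $\tr_F(x_w^2)=-2t\langle w,w\rangle$. Writing elements of $\mfg$ as block matrices for $V=V'\oplus Fu$, we get an orthogonal $G'$-equivariant decomposition
\begin{equation}\label{decomp}
\mfg=\mfg'\oplus\mfg_u\oplus V',\qquad Q(x_w)=\tr_{F_0/\Q}(t\langle w,w\rangle).
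\end{equation}
The summand $\mfg_u$ is trivial and positive definite. Since $t$ is a unit at $p$, the lattice $\mfg_p$ is the direct sum of $\mfg'_p$, $\mfg_{u,p}$ and $V_p'$.

\subsection{The induction}
\begin{prop}\label{induction}
Let $n\geq0$ and $\Lambda_p=\mfg_p$. For every good hermitian line bundle $L$ on $\mcX/R_p$, the series $\langle\hT_\mfg,L\rangle$ is modular of weight $\frac12\dim_\Q\mfg$.
\end{prop}
\begin{proof}
We may shrink the level away from $p$, which multiplies the series by a positive integer. We may enlarge $E$, because a modular lift over the larger field can be pushed forward. We may also replace $\Lambda$ by a sublattice $\Lambda'$ of index prime to $p$. Namely, the map that sends $e_\mu$ to $e_\mu$ for $\mu\in\Lambda^\vee$, and to $0$ otherwise, intertwines $\rho_{\Lambda'}$ with $\rho_\Lambda$ and takes one series to the other. The classes $L$ for which the series is modular form a subspace of $\widehat\Pic(\mcX)_\Q$.

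\emph{Line bundles that are trivial on the generic fiber:}\\
Since $\mcX$ is smooth and proper, every vertical divisor is pulled back from the Stein factorization and is therefore principal. So such a line bundle is $a(g)$ for a smooth function $g$. Then $\langle\hT_\mfg,L\rangle=\int_\mcX g\,\theta_\mfg$, which is modular by Lemma \ref{KMlemma}. This proves the case $n=0$. It also shows that, in general, modularity depends only on the class of $L$ in $\Pic(X_\C)_\Q$.

\emph{Good divisors:}\\
Let $n\geq1$, and assume the proposition for $n-1$. Consider a good divisor $Y_u$ on the component given by $g\in G(\A_f^p)$. Let $\mcY$ be the integral canonical model for $G'$, with a level in $gKg^{-1}$ that is hyperspecial at $p$ and sufficiently small elsewhere. The extension property gives a morphism $i:\mcY\to\mcX$. After enlarging $E$, there is a connected component $T$ of $\mcY$ such that $i_*T$ is a divisor whose complex fiber is a positive multiple of $Y_u$.

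It is enough to treat $L=\mcO(i_*T)$, with any metric. If $\ell$ is the canonical section, then
$$\langle\hT_\mfg,L\rangle=(i^*\hT_\mfg|T)-\int_\mcX\log|\ell|^2\,\theta_\mfg.$$
The integral is modular by Lemma \ref{KMlemma}. By Theorem \ref{madapusi} (4) and Proposition \ref{class}, the pullback $i^*\hT_\mfg$ is the series on $\mcY$ attached to the representation \eqref{decomp}. We may assume that $\Lambda$ is a direct sum of lattices in the three summands. Adding the trivial summand $\mfg_u$ just multiplies a series by the classical theta series $\theta_{\mfg_u}$, because its cycles are disjoint unions of copies of $\mcY$. So Propositions \ref{product} and \ref{divisors}, applied on $\mcY$, give
\begin{align*}
(i^*\hT_\mfg|T)&=\big\langle\hT_{\mfg'}|_T\otimes\theta_{\mfg_u},\ \hT_{V'}|_T\big\rangle\\
&=\sum_j\big\langle\hT_{\mfg'}|_T,L_j|_T\big\rangle\otimes\theta_{\mfg_u}\otimes g_j+\int_T\theta_{\mfg'}\otimes\theta_{\mfg_u}\otimes\Psi.
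\end{align*}
Extend $L_j|_T$ by the trivial bundle to the other components of $\mcY$. It is good, by Lemma \ref{moving} (1) if $n\geq2$ and trivially if $n=1$. So each pairing in the sum has a modular lift by induction. The coefficients of negative index of these lifts are the canonical representatives, and $\theta_{\mfg_u}\otimes g_j$ has rational coefficients. Hence inserting the lifts gives a lift of the left hand side. Each summand is then a function of polynomial growth, of type $\rho_\Lambda$ and of weight
$$\tfrac12\big(\dim_\Q\mfg'+\dim_\Q\mfg_u+\dim_\Q V'\big)=\tfrac12\dim_\Q\mfg.\qedhere$$
\end{proof}

\subsection{Passage to all good primes}
We return to $R=\mcO_E[1/N]$.

\begin{lem}\label{units}
We have $\bigcap_{p\nmid N}\mfL(R_p)=\mfL(R)$.
\end{lem}
\begin{proof}
Write an element of the intersection as $(\log|\sigma(\alpha)|)_\sigma$ with $\alpha\in E^\times\otimes\Q$. For each $p\nmid N$, we can write $\alpha=w\alpha_p$, where $\alpha_p$ is a unit at $p$ and $|\sigma(w)|=1$ for all $\sigma$. A power of $w$ generates $\Q$ or a CM subfield $E'\subset E$, and $w\overline w=1$. Choose $\beta\in E'^\times\otimes\Q$ whose divisor is the part of $\dv w$ above $p$. Then $(\beta/\overline\beta)^{1/2}$ has the same divisor, and all its archimedean absolute values are $1$. Dividing $\alpha$ by these elements, for the finitely many $p\nmid N$ where it is not a unit, gives an element of $R^\times\otimes\Q$.
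\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume (b). By Lemma \ref{moving} (2), the bundle $L$ is good for every $p\nmid N$. So by Proposition \ref{induction}, the series has a modular lift $\Phi_p$ over each $R_p$.

Choose a formal lift $\Phi$ of the series over $R$ whose coefficients are even in $\mu$, continuous in $v$, and canonical for $m<0$. This is possible by \eqref{lower}. The coefficients of $\Phi-\Phi_p$ are constants in $\mfL(R_p)$, and they vanish for $m<0$. In particular, $\Phi_p-\Phi_{p'}$ is a holomorphic modular form for any two primes. So for $f$ as in \eqref{criterion}, the vector
$$\CT\big(f\cdot(\Phi-\Phi_p)\big)\in\mfL(R_p)$$
is independent of $p$. By Lemma \ref{units}, it lies in $\mfL(R)$. The criterion \eqref{criterion} shows that the image of $\Phi-\Phi_p$ lies in $M_k\otimes A(R)$. Lifting this image to $M_k\otimes\R_E$ and adding $\Phi_p$ gives a modular lift over $R$.

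Now assume (a). By \eqref{center}, the components of $X_\C$ are compact quotients by congruence subgroups of $SO(V)$. These groups have property (T) since $n\geq3$. So $H^1(X_\C,\Q)=0$, and $\Pic(X_\C)_\Q$ embeds into $H^2(X_\C,\Q)$. By \cite[\S1]{BMM}, if $j<(n+1)/3$, the rational classes of type $(j,j)$ on such a quotient are spanned by products of special cycles with powers of $c_1(\mcH)$. We apply this with $j=1$. Since $\mcH$ is itself a combination of special divisors by Lemma \ref{moving} (1), every line bundle satisfies (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{periods}]
By Theorem \ref{main} and Lemma \ref{KMlemma}, the series $(\hT_\mfg|D)$ has a modular lift $\Phi$. By \eqref{lower}, it satisfies $\mathsf L\Phi=-\int_D\vartheta_\mfg$.

If $c(-m,\mu)\neq0$, Remark \ref{length} shows that the coefficient of $\Phi$ of index $(m,\mu)$ is
$$b(m,\mu)+\int_D\sum_x\xi(s_x).$$
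Here $b(m,\mu)\in\R_E$ is a constant that represents the class of $\sum_\mfp(\mcZ(m,\mu)\cdot D)_\mfp[\mfp]$ in $A(R)$, and it is zero for $m<0$. Let $T\to\infty$ in \eqref{stokes}. The coefficients of $f$ grow subexponentially, so the total contribution of the forms $\xi$ to the left hand side tends to $0$. We obtain
$$\sum_{m,\mu}c(-m,\mu)\,b(m,\mu)+\lim_{T\to\infty}\int_{\mathfrak F_T}f\cdot\Big(\int_D\vartheta_\mfg\Big)d\mathrm{vol}=0.$$
So the arithmetic divisor on $\operatorname{Spec}R$ given by the right hand sides in the corollary has class zero in $A(R)$. This means that it is $(\dv\alpha,-\log|\alpha|^2)$ for some $\alpha\in E^\times\otimes\Q$.
\end{proof}

\end{document}
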